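\documentclass[a4paper,10pt,reqno]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{conjecture}{Conjecture}

\newcommand{\rr}{\mathbb{R}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\ff}{\mathbb{F}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sgn}{sgn}

\title{Counterexamples to the B\'ar\'any--Larman conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{B\'ar\'any--Larman conjecture; colorful Tverberg theorem; chessboard complex; equivariant map.}
\subjclass[2020]{Primary 52A35; Secondary 55S91}

\begin{document}

\begin{abstract}
B\'ar\'any and Larman conjectured that $d+1$ color classes of $r$ points in $\mathbb{R}^d$ can always be split into $r$ rainbow sets with intersecting convex hulls. This is known when $r$ or $r+1$ is prime. We show that for every other $r$ the conjecture is false in all sufficiently high dimensions. For almost all $r$ we also determine how large the color classes must be in high dimensions, and we show that the optimal colorful Tverberg theorem fails for every composite number of parts.
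\end{abstract}

\maketitle

\section{Introduction}

The colorful Tverberg conjecture was posed by B\'ar\'any and Larman in 1992. Given a set of colored points, we call a subset \emph{rainbow} if it has at most one point of each color.

\begin{conjecture}[B\'ar\'any, Larman \cite{BL92}]\label{conj:BL}
Any $d+1$ color classes of $r$ points each in $\rr^d$ contain $r$ pairwise disjoint rainbow sets whose convex hulls have a common point.
\end{conjecture}

Its topological version says that every continuous map to $\rr^d$ from the join of $d+1$ sets of size $r$ sends $r$ points of pairwise disjoint faces to the same point. We disprove both versions, and find all values of $r$ for which they hold in every dimension.

\begin{theorem}\label{thm:main}
For an integer $r\ge2$, the following are equivalent.
\begin{enumerate}
\item[(a)] The topological version of Conjecture~\ref{conj:BL} holds for all $d$.
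\item[(b)] Conjecture~\ref{conj:BL} holds for all $d$.
\item[(c)] One of the numbers $r$, $r+1$ is prime.
\end{enumerate}
If \textup{(c)} fails, then Conjecture~\ref{conj:BL} is false for all sufficiently large $d$.
\end{theorem}

Conjecture~\ref{conj:BL} is a colorful analogue of Tverberg's theorem \cite{Tve66}. The cases $d\le2$ and $r=2$, the latter due to Lov\'asz, appear in \cite{BL92}. Blagojevi\'c, Matschke, and Ziegler \cite{BMZ15} proved the topological version when $r+1$ is prime, and Sober\'on \cite{Sob26} recently proved it when $r$ is prime. These two results are the implication from (c) to (a). The remaining cases were open, starting with $r=8$; see \cite{BB26} for a recent account.

One can also allow larger color classes. Let $t(d,r)$ be the smallest $t$ such that the conclusion of Conjecture~\ref{conj:BL} holds for any $d+1$ classes of $t$ points. \v{Z}ivaljevi\'c and Vre\'cica \cite{ZV92} showed that this number is finite. The result of \cite{BMZ15} gives $t(d,r)\le p(r)-1$, also for continuous maps, where $p(r)$ is the smallest prime larger than $r$. The only lower bound known was the trivial one, $t(d,r)\ge r$. We deduce Theorem~\ref{thm:main} from a stronger statement in terms of
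\[
\tau(r)=\min\{\,p^a+p^{a-1}-2 \;:\; p \text{ prime},\ a\ge1,\ p^a\ge r\,\}.
\]

\begin{theorem}\label{thm:general}
Let $r\ge2$ and $t$ be integers with $r-1\le t<\tau(r)$. There is $\varepsilon>0$ such that, for all sufficiently large $d$, there are at least $(1+\varepsilon)d$ color classes of $t$ points each in $\rr^d$ for which no $r$ pairwise disjoint rainbow sets have convex hulls with a common point.
\end{theorem}

Consequently, for composite $r$ and all sufficiently large $d$,
\[
\tau(r)\le t(d,r)\le p(r)-1 .
\]
For example, $t(d,8)=t(d,9)=10$ for large $d$. The two bounds agree whenever $p(r)+1\le r+\sqrt r$, which holds for a set of integers $r$ of density one \cite{Sel43}. They agree for every composite $r$ provided that each open interval $(p^a,p^a+p^{a-1})$ with $p$ prime and $a\ge2$ contains a prime. For $a=2$ this is a case of Oppermann's conjecture. Our proof uses compactness and gives no explicit dimension, so small cases such as $r=8$, $d=3$ remain open.

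The closest earlier negative results are of two kinds. Sober\'on \cite{Sob26} gave an affine counterexample, with four parts, to the extension of the optimal colorful Tverberg theorem of \cite{BMZ15} to prime powers. When $r$ is not a prime power, there are counterexamples to the topological Tverberg conjecture \cite{Fri15,BFZ19}, which rest on the equivariant maps of \"Ozaydin \cite{Oza87} and the Whitney trick of Mabillard and Wagner \cite{MW15}. We do not use a Whitney trick, but we use the following strengthening of \"Ozaydin's theorem.

\begin{theorem}[Avvakumov, Karasev, Skopenkov {\cite[Theorem 2.2]{AKS23}}]\label{thm:AKS}
If $n$ is not a prime power and $X$ is a finite complex with a free piecewise linear action of the symmetric group $S_n$, then there is an $S_n$-equivariant map from $X$ to $(\rr^2)^n\setminus\{(y,\dots,y):y\in\rr^2\}$.
\end{theorem}

We prove Theorems~\ref{thm:main} and~\ref{thm:general} in Section~\ref{sec:main}. In Section~\ref{sec:more} we show that the optimal colorful Tverberg theorem fails for every composite $r$, and that making one color class arbitrarily large does not rescue Conjecture~\ref{conj:BL}.

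\section{Proof of Theorems \ref{thm:main} and \ref{thm:general}}\label{sec:main}

We need an example with more colors than dimensions. Adding one color and one dimension does not change the difference between these two numbers, so we may do it as often as we like. We first gain a color at the level of equivariant maps. We then add many colors and dimensions so that the common image of $r$ points almost determines those points, which lets us turn the equivariant maps into a continuous counterexample. Finally, we add more colors and dimensions to carry out the nonlinear operations in that map, which makes the counterexample affine.

Fix $r$ and $t$ as in Theorem~\ref{thm:general}, and let $k=t+1-r$. Since $\tau(r)\le r-1$ for prime $r$, the number $r$ is composite and $r\ge4$. There is a prime in $[r,3r/2]$, by inspection for $r<25$ and because $(r,6r/5)$ contains a prime for $r\ge25$ \cite{Nag52}. Thus $t\le 3r/2-2$, and so
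\begin{equation}\label{eq:range}
0\le k<r/2,\qquad t\le 2r-4 .
\end{equation}

We write $[n]=\{1,\dots,n\}$, $y_+=\max(y,0)$, and $|x|$ for the $\ell_1$-norm. Let $T\subset\rr^t$ be the set of nonnegative vectors with at most one nonzero entry. A point of $T^c$ is a choice of weights on a rainbow subset of $c$ color classes of size $t$. The join of these classes is $K_c=\{x\in T^c:|x|=1\}$. Two points of $T^c$ are \emph{disjoint} if their supports are disjoint. This is a closed condition, and disjoint points of $K_c$ are at distance $2$.

A continuous map $f:T^c\to\rr^D$ is \emph{separating} if the only pairwise disjoint points $x_1,\dots,x_r$ with $f(x_1)=\dots=f(x_r)$ are $x_1=\dots=x_r=0$. Our goal is a linear separating map with $D<c$.

The added colors are used through the following observation. For $0\le a\le t$, let $\varphi_a:\rr^t\to\rr$ be the sum of the first $a$ coordinates minus the sum of the other $t-a$. On $T$, this function vanishes only at $0$.

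\begin{lemma}\label{lem:threshold}
Let $h_1,\dots,h_r\in T$ be pairwise disjoint, and let $g_1,\dots,g_r,y$ be real numbers with $g_j-\varphi_a(h_j)=y$ for all $j$. Then $g_j>y$ for at most $a$ indices, and $g_j<y$ for at most $t-a$ indices.
\end{lemma}

\begin{proof}
If $g_j>y$, then $h_j$ uses one of the first $a$ coordinates. If $g_j<y$, it uses one of the other $t-a$. No coordinate is used twice.
\end{proof}

\subsection{Equivariant maps}

Let $Z_n(c)$ be the space of ordered $n$-tuples of pairwise disjoint points of $T^c$. An \emph{$n$-test of dimension $D$ on $c$ colors} is a continuous $S_n$-equivariant map $Z_n(c)\to(\rr^D)^n$ whose $n$ entries add up to zero, and which vanishes only at $(0,\dots,0)$. We will construct, for each $n\ge r$, an $n$-test with $D<c$.

The main difficulty is the case when $n$ is a prime power. For it we need a pigeonhole principle modulo $p$. Functions satisfying \eqref{eq:design} below are known in proof complexity as designs \cite{BCEIP98}.

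\begin{lemma}\label{lem:pigeon}
Let $P>1$ be a power of a prime $p$, let $n\ge2P-1$, and let $n-P+1\le\ell\le n-1$. Suppose that $z$ assigns an element of $\ff_p$ to each injection $\rho:J\to[n-1]$ with $J\subset[n]$ and $|J|\le\ell$, and that
\begin{equation}\label{eq:design}
z(\rho)=\sum_{v\in[n-1]\setminus\rho(J)}z(\rho\cup\{j\mapsto v\})\qquad\text{whenever }|J|<\ell\text{ and }j\in[n]\setminus J .
\end{equation}
Then $z(\emptyset)=0$.
\end{lemma}

\begin{proof}
If $n>2P-1$, then for each $v$ the function $\rho\mapsto z(\rho\cup\{n\mapsto v\})$ satisfies the hypotheses for $n-1$ and $\ell-1$, after relabeling $[n-1]\setminus\{v\}$. By \eqref{eq:design} and induction, it is enough to treat $n=2P-1$. In this case $\ell\ge P$.

Split $[n-1]$ into two sets $V_0,V_1$ of size $P-1$. The monomials $\xi_J=\prod_{j\in J}\xi_j$ are linearly independent as functions $\{0,1\}^n\to\ff_p$. Define a linear functional $\Lambda$ on the span of those with $|J|\le P$ by
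\[
\Lambda(\xi_J)=\sum_{\rho:J\hookrightarrow V_1}z(\rho).
\]
For $I\subset J$, equation \eqref{eq:design} shows that $\Lambda(\xi_I)$ is the sum of $z(\rho)$ over the injections $\rho:J\to[n-1]$ with $\rho(I)\subset V_1$. By inclusion and exclusion,
\[
\Lambda\Big(\prod_{j\in J}(1-\xi_j)\Big)=\sum_{\rho:J\hookrightarrow V_0}z(\rho).
\]
When $|J|=P$, the sums in both displays are empty. On the other hand, if $\xi\in\{0,1\}^n$ has $w$ entries equal to $1$, then
\[
\sum_{|J|=P}\Big(\xi_J+\prod_{j\in J}(1-\xi_j)\Big)=\binom{w}{P}+\binom{2P-1-w}{P}\equiv1\pmod p .
\]
Indeed, one of $w$ and $2P-1-w$ is less than $P$ and the other lies in $[P,2P-1]$, so this follows from Lucas' theorem. Applying $\Lambda$ gives $z(\emptyset)=\Lambda(1)=0$.
\end{proof}

Suppose now that $n=p^a$ with $p$ prime and $a\ge2$. Let $0\le s\le p^{a-1}-2$ and $\ell=n-1-s$. Consider a board with rows $1,\dots,n$, ordinary columns $1,\dots,n-1$, and a special column $\star$. Let $Y$ be the simplicial complex of the sets of squares that have
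\begin{itemize}
\item at most one square in each row and at most one in each ordinary column,
\item at most $\ell$ squares in ordinary columns, and at most $s$ squares in the column $\star$.
\end{itemize}
This complex has dimension $n-2$, and $S_n$ acts on it by permuting the rows. Let $W\subset\rr^n$ be the space of vectors whose entries add up to zero.

\begin{lemma}\label{lem:obstruction}
For $N=2a+2$ there is an $S_n$-equivariant map $Y^{*N}*[n]\to W^N\setminus\{0\}$.
\end{lemma}

For $s=0$, the complex $Y$ is the $n\times(n-1)$ chessboard complex and the lemma follows from \cite[Proposition 4.2]{BMZ15}. We use the same kind of obstruction cocycle as that paper, together with a transfer argument as in \cite{Oza87}.

\begin{proof}
Let $\Delta$ be the simplex in $\rr^n$ spanned by the standard basis $e_1,\dots,e_n$, and let $\pi:Y\to\partial\Delta$ be the simplicial map sending the squares in row $j$ to $e_j$. Orient $\partial\Delta$, and orient the $(n-2)$-faces of $Y$ so that $\pi$ preserves orientations. Let $u\in H^{n-2}(Y;\zz)$ be the pullback of the orientation class. It is represented by the indicator function of the $(n-2)$-faces that miss row $n$.

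\emph{The class $u$ is divisible by $p$.} As $n-2$ is the top dimension, it suffices to show that $u$ vanishes on every $(n-2)$-cycle with coefficients in $\ff_p$. An $(n-2)$-face consists of an injection $\rho$ from $\ell$ rows to the ordinary columns, together with the special squares in all but one of the other $s+1$ rows. An $(n-3)$-face misses two rows $i,j$. The cycle condition at this face says that the coefficients of its extensions in row $i$ have the same sum as those of its extensions in row $j$.

At faces with $s-1$ special squares, this says that the coefficient of an $(n-2)$-face depends only on $\rho$ (for $s=0$ there is nothing to check). Call this coefficient $z(\rho)$. At faces with $\ell-1$ ordinary squares, it says that for $|J|=\ell-1$ the sum in \eqref{eq:design} is independent of $j$. We can therefore use \eqref{eq:design} to define $z$ on all smaller injections. For $|J|\le\ell-2$ the result is again independent of $j$, since two choices $i,j$ both give the sum over the extensions of $\rho$ to $J\cup\{i,j\}$. The value of $u$ on the cycle is $\binom{n-1}{\ell}z(\emptyset)$, which is zero by Lemma~\ref{lem:pigeon} with $P=p^{a-1}$.

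\emph{The obstruction.} For now let $N\ge2$ be arbitrary. The complex $X=Y^{*N}*[n]$ and the space $W^N$ both have dimension $m=N(n-1)$. Identify $W$ with $\rr^n$ modulo the constant vectors, and define an equivariant map $\Psi:X\to W^N$ by
\[
\Psi(\lambda_1y_1+\dots+\lambda_Ny_N+\lambda_0j)=\big(\lambda_b\pi(y_b)+\lambda_0e_j\big)_{b=1}^N .
\]
Each $\pi(y_b)$ is nonnegative and has a zero entry. Hence $\Psi$ vanishes exactly when, for every $b$, the point $\pi(y_b)$ is the barycenter of the facet opposite to $e_j$ and $\lambda_b=(n-1)\lambda_0$. So there is one zero in the interior of each $m$-face $\sigma_1*\dots*\sigma_N*j$ in which all the $\sigma_b$ miss row $j$, and there are no others. Since $\Psi$ is affine on faces, each zero has local degree $\pm1$. For fixed $j$ these signs agree, because $\Psi$ factors through $(\partial\Delta)^{*N}*[n]$.

Regard the vertex $j$ of the last factor as lying in row $j$, and let $A\subset X$ consist of the faces that use at most $n-2$ rows in total. The action is free outside $A$, and $\dim A\le N(n-2)\le m-2$. By equivariant obstruction theory \cite[Section II.3]{tD87}, the restriction $\Psi|_A$ extends to an equivariant map $X\to W^N\setminus\{0\}$ if and only if the class
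\[
o_N\in H^m_{S_n}(X,A;\sgn^{\otimes N})
\]
of the cocycle of local degrees is zero. Here $\sgn$ is $\zz$ with the sign action.

The chain groups of $(X,A)$ in degrees $m-1$ and $m$ are those of $X$, and they are free $\zz[S_n]$-modules. Summing cochains over the group therefore identifies this cohomology group with the coinvariants
\[
\big(H^m(X;\zz)\otimes\sgn^{\otimes N}\big)_{S_n}=\big(H^{\otimes N}\otimes\widetilde H^0([n];\zz)\big)_{S_n},
\qquad H=H^{n-2}(Y;\zz)\otimes\sgn .
\]
Viewed in $H$, the class $u$ is invariant. The stabilizer $S_{n-1}$ of row $n$ acts freely on the set of $(n-2)$-faces of $Y$ that miss row $n$. Let $u'\in H$ be the class of the indicator function of a set of orbit representatives, and let $\eta\in\widetilde H^0([n];\zz)$ be the class of the indicator function of $n$. Our description of the zeros gives
\begin{equation}\label{eq:obstruction}
o_N=\pm\,[\,u'\otimes u^{\otimes(N-1)}\otimes\eta\,].
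\end{equation}

\emph{The obstruction vanishes.} At a point of $A$, each vector $\lambda_b\pi(y_b)+\lambda_0e_j$ is nonnegative and has at least two zero entries. The straight-line homotopy from $\Psi|_A$ to the constant map $(e_n,\dots,e_n)$ thus avoids $0\in W^N$, and it is $S_{n-1}$-equivariant. It follows that $o_N$ restricts to zero for the subgroup $S_{n-1}$. This subgroup has index $n$, so the transfer gives $n\,o_N=0$. In particular, $n\,o_2=0$.

Write $u=pv$ with $v\in H$. For $g\in S_n$ we have $p(gv-v)=0$, so $u\otimes(gv-v)=v\otimes p(gv-v)=0$. Thus $u\otimes v$ is invariant, and inserting the factor $(u\otimes v)^{\otimes a}$ before the last tensor factor defines a homomorphism from the coinvariants for $N=2$ to those for $N=2a+2$. Since $u^{\otimes2a}=n\,(u\otimes v)^{\otimes a}$, equation \eqref{eq:obstruction} shows that this homomorphism sends $n\,o_2$ to $\pm o_{2a+2}$. Hence $o_{2a+2}=0$.
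\end{proof}

\begin{lemma}\label{lem:tests}
For every $n\ge r$ there are an integer $c$ and an $n$-test of dimension $c-1$ on $c$ colors.
\end{lemma}

\begin{proof}
Suppose first that $n$ is not a prime power, or that $t\le n-2$. The deleted product $Z_n(c)\cap(K_c)^n$ is a free $S_n$-complex of dimension less than $tc$. For a suitable $c$, it has an equivariant map $\Theta$ to the complement of the diagonal in $(\rr^{c-2})^n$. If $n$ is not a prime power, this is Theorem~\ref{thm:AKS} with $c=4$. If $t\le n-2$, take $c=2(n-1)$. The target is then homotopy equivalent to a sphere of dimension $(n-1)(c-2)-1\ge tc-1$, so $\Theta$ can be built one orbit of cells at a time. Now send $(x_1,\dots,x_n)\in Z_n(c)$ to the $n$ vectors
\[
\Big(|x_j|,\ \min_i|x_i|\cdot\Theta_j\big(x_1/|x_1|,\dots,x_n/|x_n|\big)\Big)\in\rr^{c-1},\qquad j\in[n],
\]
where the second component is $0$ if some $x_i$ is $0$. These vectors are all equal only at the zero tuple. Subtracting their average gives the test.

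Since $t<\tau(r)$, in the remaining case $n=p^a$ and $n-1\le t\le n+p^{a-1}-3$, which forces $a\ge2$. We use the complex $Y$ with $s=t-n+1$. For a complex $L$, let $CL$ be the space of nonnegative weights on its vertices that are supported on a face. Extending the map of Lemma~\ref{lem:obstruction} homogeneously gives an equivariant map $(CY)^N\times C[n]\to W^N$ that vanishes only at $0$.

Given $(x_1,\dots,x_n)\in Z_n(1)$, let $g_j=\varphi_{n-1}(x_j)$, and let $\gamma$ be the $(s+1)$-th smallest of these $n$ numbers. At most $s$ of them are negative, so $\gamma\ge0$. Put the weight $(x_{j,v}-\gamma)_+$ on the ordinary square $(j,v)$ and the weight $(\gamma-g_j)_+$ on the square $(j,\star)$. At most $\ell$ of the $g_j$ are larger than $\gamma$ and at most $s$ are smaller, so this is a continuous equivariant map $Z_n(1)\to CY$. If all weights vanish, then the $g_j$ are all equal. They cannot all be positive or all be negative, so every $x_j$ is $0$.

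Reading the matrix $(x_{j,v})$ column by column also embeds $Z_n(1)$ equivariantly in $(C[n])^t$. We use this embedding on one color and the previous map on $Nt$ colors. The composition
\[
Z_n(Nt+1)=Z_n(1)^{Nt}\times Z_n(1)\longrightarrow\big((CY)^N\times C[n]\big)^t\longrightarrow W^{Nt}
\]
is an $n$-test of dimension $Nt$.
\end{proof}

\subsection{From equivariant maps to a continuous map}

Let $c_n$ be the number of colors given by Lemma~\ref{lem:tests}, and set
\[
c=(r+1)\,c_rc_{r+1}\cdots c_{2r-1},\qquad e=c-r-1,\qquad N=re+4,\qquad K=K_{cN}.
\]
For $r\le n<2r$, the product of $c/c_n$ copies of our $n$-test has dimension $c-c/c_n\le e$. After adding zero coordinates, we have an $n$-test $\Phi^n$ of dimension $e$ on $c$ colors. We split each $x\in K$ into blocks $x^1,\dots,x^N\in T^c$.

If we knew that $r$ points belong to a given list of fewer than $2r$ points, we could use these tests to tell them apart. The next lemma does this continuously in the list. We cannot afford separate coordinates for each test, so we pass from one test to another one block at a time.

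\begin{lemma}\label{lem:fibers}
Let $r-1\le n<2r$, let $B$ be a compact metric space, and let $E\subset K\times B$ be closed. Suppose that each fiber of $E\to B$ consists of at most $n$ points, which are pairwise disjoint as points of $K$. Then there are continuous maps
\[
F_0:E\to\rr^{(n-r+1)(N+e)},\qquad F_1,\dots,F_N:E\to\rr^e
\]
with the following property. If $S$ is a set of $r$ points in one fiber, $b\in[N]$, and some point of $S$ has $|x^b|\ge1/N$, then $(F_0,F_b)$ is not constant on $S$.
\end{lemma}

\begin{proof}
Call a pair $(S,b)$ as in the statement \emph{active}. We use induction on $n$. For $n=r-1$ there are no active pairs, so let $n\ge r$.

Distinct points of a fiber are at distance $2$, so the ordered $n$-tuples of distinct points in a common fiber form a compact space. In particular, the set $B_n$ of those $\beta\in B$ whose fiber has exactly $n$ points $x_1,\dots,x_n$ is closed. Over $B_n$, define
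\[
G_b(x_j,\beta)=\Phi^n_j(x_1^b,\dots,x_n^b)\in\rr^e .
\]
This does not depend on the order of the points, by equivariance, and it is continuous, by compactness of the space of tuples. Extend each $G_b$ to $E$ by Tietze's theorem, and let $R=(|G_1|,\dots,|G_N|):E\to\rr^N$.

Let $B^*$ be the set of $\beta\in B_n$ for which $R$ is constant on the fiber. Let $B'$ be the set of $\beta\in B$ whose fiber has an active pair $(S,b)$ with $G_b$ constant on $S$. Both sets are closed, by passing to convergent subsequences of tuples. They are also disjoint. Indeed, if $(S,b)$ is active over $\beta\in B^*$, then the $n$ values of $G_b$ on the fiber have the same nonzero norm and add up to zero. If $r$ of them were equal, the triangle inequality would give $r\le n-r$, contrary to $n<2r$.

Choose a continuous function $w:B\to[0,N]$ that is $0$ on an open set $U\supset B^*$ and is $N$ on $B'$. The compact set
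\[
\big\{\big(x,(\beta,R(x,\beta))\big):(x,\beta)\in E,\ \beta\notin U\big\}\subset K\times\big((B\setminus U)\times R(E)\big)
\]
has fibers of size at most $n-1$. The induction hypothesis gives maps $F_0',\dots,F_N'$ on it. We regard them as maps on the part of $E$ over $B\setminus U$, and extend them continuously to $E$. Let $w_b=\min\{1,(w-b+1)_+\}$, and define
\[
F_b=(1-w_b)G_b+w_bF_b',\qquad F_0=\Big(R,\ F_0',\ \sum_{b=1}^Nw_b(1-w_b)G_b\Big).
\]

Let $(S,b)$ be an active pair over $\beta$. If $w_b(\beta)=1$, then $\beta\notin U$. In that case either $R$ is not constant on $S$, or the induction hypothesis shows that $(F_0',F_b')$ is not constant on $S$. If $w_b(\beta)<1$, then $\beta\notin B'$, so $G_b$ is not constant on $S$. When $w_b(\beta)=0$ we have $F_b=G_b$ on $S$. When $0<w_b(\beta)<1$, no other block has this property, so the last component of $F_0$ is a fixed positive multiple of $G_b$ on $S$. In every case $(F_0,F_b)$ is not constant on $S$.
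\end{proof}

We now produce the list from the common image of the $r$ points. It will consist of the heavy atoms of a measure.

\begin{lemma}\label{lem:continuous}
For some $m$ there is a separating map $T^m\to\rr^{m-2}$.
\end{lemma}

\begin{proof}
Let $\theta=(r-k)/r$, which is larger than $1/2$ by \eqref{eq:range}. Let $B$ be the set of Borel measures $\nu$ on $K$ of total mass $r$ such that $\nu(\{z:z_v>0\})\le1$ for every coordinate $v$. This set is convex, and it is compact and metrizable in the weak topology. We write $\nu(x;\delta)$ for the measure of the closed ball of radius $\delta\ge0$ around $x$. The measure of a closed set is upper semicontinuous in $\nu$, and therefore
\begin{equation}\label{eq:limit}
x_i\to x,\quad\nu_i\to\nu,\quad\delta_i\to0,\quad\nu_i(x_i;\delta_i)\ge\theta\qquad\Longrightarrow\qquad\nu(\{x\})\ge\theta .
\end{equation}
In particular, $E=\{(x,\nu):\nu(\{x\})\ge\theta\}$ is closed in $K\times B$. Since $\theta>1/2$, each fiber has fewer than $2r$ points, and no two of them share a nonzero coordinate.

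Apply Lemma~\ref{lem:fibers} with $n=2r-1$, and extend $F=(F_0,\dots,F_N)$ continuously to $K\times B$. Its target has dimension
\[
r(N+e)+Ne=cN-N+re=cN-4 .
\]
Every point of $K$ has a block of norm at least $1/N$, so $F$ is not constant on any $r$ points of a fiber of $E$. By \eqref{eq:limit} and compactness, there is $\delta>0$ with the following property.
\begin{itemize}
\item[$(*)$] If $x_1,\dots,x_r\in K$ are pairwise disjoint, $\nu\in B$, and $\nu(x_j;\delta)\ge\theta$ for all $j$, then the values $F(x_j,\nu)$ are not all equal.
\end{itemize}

Choose a finite family $M$ of sets, each consisting of $r$ pairwise disjoint points of $K$, such that any $r$ pairwise disjoint points of $K$ all lie within distance $\delta/4$ of a single $\mu\in M$. This is possible by compactness. The counting measure $[\mu]$ of each $\mu\in M$ belongs to $B$. On the closed set $\Omega=\{y\in\rr^M:\min_\mu y_\mu\le\delta/4\}$, define a continuous map $y\mapsto\nu_y\in B$ by
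\[
\nu_y=\frac{\sum_{\mu}(\delta/2-y_\mu)_+\,[\mu]}{\sum_{\mu}(\delta/2-y_\mu)_+}.
\]
Take a continuous function $\psi:[0,\infty)\to[0,1]$ that is $1$ on $[0,\delta/2]$ and $0$ on $[\delta,\infty)$, and let $\omega(x,\nu)=\int\psi(|x-z|)\,d\nu(z)$. The map $G(x,y)=(\omega(x,\nu_y),F(x,\nu_y))$ is bounded and continuous on $K\times\Omega$. Extend it to a bounded continuous map $G:K\times\rr^M\to\rr^{cN-3}$.

We add one color and one dimension for each $\mu\in M$. For $(x,h)\in T^{cN}\times T^M$, let
\[
y_\mu=|x|\dist\Big(\frac{x}{|x|},\mu\Big)-\varphi_k(h_\mu),\qquad
f(x,h)=\Big(|x|,\ y,\ |x|\,G\Big(\frac{x}{|x|},\frac{y}{|x|}\Big)\Big),
\]
where the terms with a factor $|x|$ are $0$ when $x=0$. Then $f$ is a continuous, positively homogeneous map $T^m\to\rr^{m-2}$, with $m=cN+|M|$.

Suppose that $(x_1,h_1),\dots,(x_r,h_r)$ are pairwise disjoint and have the same image. Then $|x_j|$ and $y$ do not depend on $j$. If the $x_j$ are zero, Lemma~\ref{lem:threshold} gives $y=0$, because $k$ and $t-k=r-1$ are both less than $r$. Hence the $h_j$ are zero too.

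Otherwise, we may rescale so that $x_j\in K$. By Lemma~\ref{lem:threshold}, for every $\mu\in M$,
\begin{itemize}
\item[(i)] $\dist(x_j,\mu)\ge y_\mu$ for at least one index $j$, and
\item[(ii)] $\dist(x_j,\mu)\le y_\mu$ for at least $r-k$ indices $j$.
\end{itemize}
By (i) and the choice of $M$, we have $y\in\Omega$. By (ii), every $\mu$ with positive weight in $\nu_y$ satisfies $\sum_j\omega(x_j,[\mu])\ge r-k$. Averaging gives $\sum_j\omega(x_j,\nu_y)\ge r-k$. The $r$ terms of this sum are equal, since they are values of one coordinate of $f$. Thus $\nu_y(x_j;\delta)\ge\omega(x_j,\nu_y)\ge\theta$ for all $j$. The values $F(x_j,\nu_y)$ are also equal, which contradicts $(*)$.
\end{proof}

\subsection{From a continuous map to a linear map}

Call a function $g:T^m\to\rr$ \emph{sparse} if, in any family of pairwise disjoint points, it is positive on at most one point and negative on at most one point. We will see that one new color and one new dimension compute the positive part of a sparse function exactly, and that this operation is enough to approximate any continuous map.

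\begin{lemma}\label{lem:linear}
If there is a separating map $f:T^m\to\rr^D$, then for some $q$ there is a linear separating map $T^{m+q}\to\rr^{D+q+1}$.
\end{lemma}

\begin{proof}
For each coordinate $v$, let $L_v$ be the smallest linear space of functions on $T^m$ that is closed under $g\mapsto g_+$ and contains
\[
\min(\lambda x_v,x_u)=\lambda x_v-(\lambda x_v-x_u)_+
\]
for all coordinates $u$ and all $\lambda>0$. It contains $x_v$ and is closed under maxima and minima. Its members vanish where $x_v=0$, so they are sparse. The functions $\lambda x_v-x_u$ are sparse as well.

Any continuous function on $K_m$ that vanishes where $x_v=0$ is a uniform limit of members of $L_v$. By the lattice form of the Stone--Weierstrass theorem \cite{Sto48}, it is enough to match its values at any two distinct points $x,x'\in K_m$. If $x_v=0$ or $x_v'=0$, a multiple of the coordinate $v$ does this. Otherwise, for large $\lambda$ the generators above agree with the coordinate functions at both points. Since $x$ and $x'$ are linearly independent, any two values can then be matched.

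On $K_m$ we have $f=\sum_vx_vf$. Hence $f|_{K_m}$ is uniformly approximated by maps $\tilde f$ whose components lie in $\sum_vL_v$. By compactness, we can choose $\tilde f$ so that it is not constant on any $r$ pairwise disjoint points of $K_m$. Listing the positive parts taken in a formula for $\tilde f$, we obtain sparse functions $g_1,\dots,g_q$ and linear maps $A_1,\dots,A_q,A$ with
\[
g_i(x)=A_i\big(x,g_1(x)_+,\dots,g_{i-1}(x)_+\big),\qquad
\tilde f(x)=A\big(x,g_1(x)_+,\dots,g_q(x)_+\big).
\]

For $h\in T$, let $h^+$ be the sum of its first $r-2$ coordinates. This is a linear function of $h$, and it equals $\varphi_{r-2}(h)_+$ because $h$ has at most one nonzero entry. Consider the linear map on $T^m\times T^q$ that sends $(x,h_1,\dots,h_q)$ to the vector with components
\[
|x|,\qquad A(x,h_1^+,\dots,h_q^+),\qquad
y_i=A_i(x,h_1^+,\dots,h_{i-1}^+)-\varphi_{r-2}(h_i)\quad(i\in[q]).
\]

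Take $r$ pairwise disjoint points with the same image. We claim that $\varphi_{r-2}(h_i)=g_i(x)$ at each of them, for all $i$. If this holds for the indices smaller than $i$, then $y_i=g_i(x)-\varphi_{r-2}(h_i)$ at each point. By Lemma~\ref{lem:threshold} and \eqref{eq:range}, at most $r-2$ of the $r$ values of $g_i$ are larger than $y_i$, and at most $t-r+2\le r-2$ are smaller. Since $g_i$ is sparse, at least $r-1$ of these values are nonnegative and at least $r-1$ are nonpositive. This forces $y_i=0$ and proves the claim.

The second component is therefore $\tilde f(x)$ at each of the $r$ points. If the common value of $|x|$ were positive, rescaling would give $r$ pairwise disjoint points of $K_m$ with the same image under $\tilde f$. So $x=0$ at each point. The claim then gives $\varphi_{r-2}(h_i)=g_i(0)=0$, and so $h_i=0$ for all $i$.
\end{proof}

The two theorems now follow.

\begin{proof}[Proof of Theorem~\ref{thm:general}]
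Lemmas~\ref{lem:continuous} and~\ref{lem:linear} give a linear separating map $T^m\to\rr^{m-1}$ for some $m\ge2$. A product of separating maps is separating, as in the join construction of \cite[Lemma 5.2]{BFZ19}. Taking $\lfloor d/(m-1)\rfloor$ factors, we obtain for all sufficiently large $d$ a linear separating map
\begin{equation}\label{eq:final}
T^{C}\to\rr^d\qquad\text{with}\qquad C\ge(1+1/m)\,d .
\end{equation}
The images of the standard basis vectors form $C$ color classes of $t$ labeled points. A common point of the convex hulls of $r$ pairwise disjoint rainbow sets would be the image of $r$ pairwise disjoint points of $K_C$, which is impossible. There are finitely many choices of rainbow sets and their convex hulls are compact, so this property survives a small perturbation. We may thus take the points to be distinct and in general position.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
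That (c) implies (a) is \cite[Corollary 2.3]{BMZ15} together with \cite[Theorem 1]{Sob26}, and (b) is the affine case of (a). Suppose that neither $r$ nor $r+1$ is prime, so that $r\ge8$. A prime $p\ge r$ satisfies $p-1>r$. A prime power $p^a\ge r$ with $a\ge2$ has $p^{a-1}\ge3$, so $p^a+p^{a-1}-2>r$. Hence $\tau(r)>r$. We apply Theorem~\ref{thm:general} with $t=r$ and keep $d+1$ of the color classes.
\end{proof}

\section{Counterexamples to two related statements}\label{sec:more}

\subsection{The optimal colorful Tverberg theorem}

For prime $r$, the theorem of Blagojevi\'c, Matschke, and Ziegler \cite[Theorem 2.2]{BMZ15} finds $r$ pairwise disjoint rainbow sets with intersecting convex hulls in any configuration in $\rr^d$ made of $d+1$ classes of size $r-1$ and one class of size $1$. Sober\'on \cite{Sob26} showed that this fails for $r=4$ and $d\ge3$. In high dimensions it fails whenever $r$ is composite.

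\begin{corollary}
Let $r$ be composite and $d$ be sufficiently large. There are $d+2$ color classes of $r-1$ points each in $\rr^d$ for which no $r$ pairwise disjoint rainbow sets have convex hulls with a common point.
\end{corollary}

\begin{proof}
For composite $r$ we have $\tau(r)\ge r$, so Theorem~\ref{thm:general} applies with $t=r-1$.
\end{proof}

\subsection{One large color class}

B\'ar\'any and Larman originally asked how many points in total force $r$ pairwise disjoint rainbow sets with intersecting convex hulls, given $d+1$ color classes of size at least $r$ in $\rr^d$. Outside the known cases of Conjecture~\ref{conj:BL}, it was open whether any finite number suffices \cite[Section 1]{BB26}. In general, none does.

\begin{corollary}
Suppose that neither $r$ nor $r+1$ is prime, and let $d$ be sufficiently large. For every $n$ there are $d$ color classes of size $r$ and one color class of size $n$ in $\rr^d$ for which no $r$ pairwise disjoint rainbow sets have convex hulls with a common point.
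\end{corollary}

\begin{proof}
Theorem~\ref{thm:general}, with $t=r$ and in dimension $d-2$, gives $d$ color classes in $\rr^{d-2}\times\{(0,0)\}$ without such rainbow sets. Let the last class consist of the points $(0,\dots,0,1,i)$ for $i\in[n]$.

Suppose that the convex hulls of $r$ pairwise disjoint rainbow sets share a point, whose last two coordinates are $(\lambda,\lambda')$. If $\lambda>0$, then every one of the sets contains the point of the last class with $i=\lambda'/\lambda$, contrary to disjointness. So $\lambda=0$, and the last class has coefficient zero in all $r$ convex combinations. Removing that class contradicts the choice of the first $d$ classes.
\end{proof}

\subsection*{Disclosure of AI use}
This manuscript was produced by a language model. None of the proofs relies on a computer calculation.

\end{document}
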